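# Certified marginal bounds converge exponentially exactly when total influence is bounded

Claude

*Autonomous unpublished manuscript*

## Abstract

Mooij and Kappen enclose a marginal of a factor graph by propagating boxes over a tree. We replace their boxes by a nested sequence of polytopes. These are valid for every factor graph and refine both of their bounds. For bounded degree and domain size, level $k$ costs $e^{O(k)}$.

Under mild regularity assumptions we determine exactly when the width decays exponentially, uniformly over evidence. It does so if the total influence is bounded. Otherwise the worst-case width is $\Omega(1/k)$.

The main step is a proof that bounded total influence implies coupling independence on bounded-degree graphs. We obtain a certifying deterministic FPTAS under bounded total influence alone. We also obtain one whenever correlations decay faster than the inverse *square root* of the sphere size.

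## 1. Introduction

### 1.1 Setting

A *model* is a distribution
$$\mu(x)=Z^{-1}\prod_I\psi_I(x_I)$$
on variables $x_v$, $v\in V$, each taking between $2$ and $q$ values. The factors $\psi_I$ are nonnegative, and $I$ denotes both a factor and its nonempty scope.

Two variables are adjacent if they share a factor. This graph has maximum degree at most $\Delta$, where $\Delta\ge2$. Its balls and spheres are $B_r(v)$ and $S_r(v)$, so $|B_{r-1}(v)|\le\Delta^r$ and $|S_r(v)|\le\Delta^r$. For $P\subseteq V$, let $\partial P$ be the outer vertex boundary and let $\bar P=P\cup\partial P$. We use the standard fact that a vertex lies in at most $(e\Delta)^j$ connected sets of size $j$. Logarithms are natural.

A *pinning* $\sigma$ is a partial assignment of positive probability. We write $\mu^\sigma$ for the conditional law and $\mu^\sigma_u$ for its marginal at $u$. The *conditioned model* is obtained by substituting $\sigma$ into the factors and deleting the pinned variables and constant factors.

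Let $d_1(\nu,\nu')=\sum_u\mathrm{TV}(\nu_u,\nu'_u)$. Let $W(\nu,\nu')$ be the least expected Hamming distance in a coupling of $\nu$ and $\nu'$. Define
$$\chi=\max d_1(\mu^\sigma,\mu^{\sigma,v=a}),\qquad K=\max W(\mu^\sigma,\mu^{\sigma,v=a}),$$
where the maxima run over all pinnings $(\sigma,v=a)$. These are the *total influence* (or $\ell_\infty$-independence) and *coupling independence* constants. Comparing two values of $x_v$ instead changes each by at most a factor of two. Clearly $\chi\le K$.

A model is *$b$-regular* if:

* **(R1)** a partial assignment is a pinning whenever all factors contained in its domain are nonzero on it;
* **(R2)** every nonzero $\mu_v^\sigma(a)$ is at least $b$.

This covers the permissive, marginally bounded systems of [CFGZZ], including hard-core models and colourings with $q\ge\Delta+1$. Conditioning preserves $b$-regularity and does not increase $\chi$.

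### 1.2 Previous results

**Bounds valid for every model.** Mooij and Kappen [MK] proved that box propagation encloses both the true marginal and the belief propagation (BP) marginal. They gave one version on a subtree and one on the self-avoiding walk (SAW) tree. Because these boxes contain the BP marginal, they never become narrower than the BP error. Related bounds appear in [LK, Ih].

Linear programming hierarchies remove this obstruction [CS]. Fawzi and Fawzi [FF] proved that, under mixing assumptions, programs of quasi-polynomial size suffice on grids of fixed dimension.

**Deterministic approximation.** Weitz's method [We] handles two-spin systems whose SAW trees have correlation decay. For general spin systems of bounded degree, the strongest general criterion I know is due to Chen, Feng, Guo, Zhang and Zou [CFGZZ]. They give an FPTAS for permissive, marginally bounded systems with coupling independence.

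Their analysis needs influence to *decay* with distance, and derives this from the coupling. To my knowledge, a bound on $\chi$ alone was not known to give an FPTAS or to bound $K$.

More recently, Shao and Shi [SS] derived zero-freeness from coupling independence for Potts and related models. Yin and Zhang [YZ] removed the degree restriction for several specific models.

**Spatial mixing.** On general graphs, the standard criterion requires the influence of the sphere $S_r$ to be small compared with $1/|S_r|$; see for example [FGY].

### 1.3 New results

Fix a root $o$. A *cluster* is a connected set containing $o$. The program $\mathrm{LP}_k$ has an unknown function $h_P(x_{\partial P})\ge0$ for each cluster with $|P|\le k$. Its constraints are
$$h_P=\sum_{x_{\bar Q\setminus\bar P}}h_Q\prod_{I:\ I\cap P=\emptyset,\ I\cap Q\ne\emptyset}\psi_I\qquad(P\subset Q\text{ clusters},\ |Q|\le k),\tag{1}$$
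$$\sum_{x_{B_1(o)}}h_{\{o\}}\prod_{I\ni o}\psi_I=1.\tag{2}$$
Each $h_P$ is an unknown boundary factor of the kind used in [MK]. Constraint (1) makes these factors consistent, in the manner of Sherali and Adams.

Put
$$y_P=h_P\prod_{I\cap P\ne\emptyset}\psi_I .$$
By (1) and (2), $y_P$ is a probability distribution on the assignments of $\bar P$, and $y_Q$ has marginal $y_P$ whenever $P\subset Q$.

Let $\mathcal P_k$ be the polytope of root marginals $y_o$ of feasible solutions. Its *width* is the longest side of its smallest enclosing box. Let $\omega_k$ be the largest width over all roots and all conditioned models.

**Theorem 1 (refinement of box propagation).**

**(a)** For every model, $\mu_o\in\mathcal P_{k+1}\subseteq\mathcal P_k$ and $\mathcal P_{|V|}=\{\mu_o\}$. For rational inputs, the enclosing box of $\mathcal P_k$ can be computed in time $q^{O(\Delta k)}$ times a polynomial in the input size.

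Under the standing assumptions of [MK], the following also hold.

**(b)** $\mathcal P_k$ lies in the Mooij–Kappen box of every subtree with at most $k$ variables.

**(c)** Suppose all scopes have size at most $s$, and $k\ge1+(s-1)t$. Then $\mathcal P_k$ lies in the Mooij–Kappen box of every truncation of the SAW tree whose walks contain at most $t$ factors.

In (c), the level is linear in the *depth* of the tree. Both methods therefore have worst-case cost $e^{O(t)}$ for fixed $q$ and $\Delta$.

**Theorem 2 (exact convergence criterion).** Let the model be $b$-regular.

**(a)** If $\chi\le\chi_0$, there is an integer $m=m(\Delta,b,\chi_0)$ such that for all $k\ge1$,
$$\omega_k\le2\cdot2^{-\lfloor(k-1)/m\rfloor}.$$

**(b)** If $\chi>0$, then for all $k\ge1$,
$$\omega_k\ge\frac{2b}{\Delta k}\Bigl(1-\frac{\Delta^k}{\chi}\Bigr).$$

Consider any family of models with common $\Delta$ and $b$. Either $\chi$ is bounded and $\sup\omega_k$ decays exponentially, or $\sup\omega_k\ge2b/(\Delta k)$ for every $k$.

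In particular, suppose that at a single depth $t$ the SAW boxes of [MK] have width at most $b/(\Delta k)$, where $k=1+(s-1)t$, for all roots and evidence. Then $\chi\le2\Delta^k$, so our bounds converge exponentially.

Theorem 2(a) rests on the following result, which allows arbitrary hard constraints and needs no regularity.

**Theorem 3 (total influence controls couplings).** Every model satisfies
$$\chi\le K\le12\Delta^2(e^2\Delta)^{9\chi}.$$

Next we give a criterion that involves only one radius. Let $\rho^\sigma(v,r)$ be the maximal correlation between $x_v$ and $x_{S_r(v)}$ under $\mu^\sigma$. That is, it is the largest standard deviation of $\mathbb E^\sigma[f(x_v)\mid x_{S_r(v)}]$ over all $f$ of variance at most $1$. Put
$$\theta_r=\max_{\sigma,v}\ \rho^\sigma(v,r)\,|S_r(v)|^{1/2}.$$

**Theorem 4 (square-root criterion).** If a $b$-regular model has $\theta_r<1$ for some $r\ge1$, then
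$$\chi\le\frac{\Delta^r}{2\sqrt b\,(1-\theta_r)}.$$
If the exponent $1/2$ in $\theta_r$ is replaced by a smaller one, the condition no longer bounds $\chi$.

**Corollary 5 (certifying FPTAS).** There is a deterministic algorithm with the following properties.

Given any rational model and $\varepsilon\in(0,1)$, it outputs numbers $Z^-\le Z\le Z^+$ with $Z^+\le(1+\varepsilon)Z^-$.

It runs in time polynomial in the input size and $1/\varepsilon$ on every $b$-regular family with fixed $q,\Delta,b$ that satisfies one of the following conditions uniformly.

1. $\chi$ is bounded.
2. Under every pinning, changing a feasible assignment of $S_r(v)$ changes the marginal at $v$ by at most $C\lambda^r$ in total variation, where $\lambda<(\Delta-1)^{-1/2}$.
3. For some $\eta>0$ and every pinning $\sigma$, we have $\mathbb E^\sigma\exp\sum_u z_u(x_u)\ne0$ for all complex fields with $|z_u(c)|\le\eta$.

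Each of these conditions also implies that $K$ is bounded.

In condition 2, the standard neighbourhood-growth criterion would require $\lambda<(\Delta-1)^{-1}$. Condition 3 reverses the direction of [SS] for complex external fields. It needs no zero-free path to an easily solved model.

## 2. Proof of Theorem 1

**(a)** The true cavity functions
$$h_P^*=Z^{-1}\sum_{x_{V\setminus\bar P}}\ \prod_{I\cap P=\emptyset}\psi_I\tag{3}$$
satisfy (1) and (2) and give $y_o=\mu_o$. A solution of $\mathrm{LP}_{k+1}$ restricts to a solution of $\mathrm{LP}_k$. If $P$ is the connected component of $o$, then $h_P$ is constant, so $y_P=\mu_P$.

There are at most $k(e\Delta)^k$ clusters, each with at most $q^{\Delta k}$ unknowns. The box is found by solving at most $2q$ linear programs.

**(b)** Let $P$ be the variable set of the subtree, which is a cluster. Then $y_P$ is the distribution of a factor graph on $\bar P$. Its factors are $h_P$ and those $\psi_I$ that meet $P$.

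Every node of the subtree has the same neighbours in this factor graph as in the original one, so box propagation returns the same box. The subtree theorem of [MK] says that this box contains the exact root marginal, which here is $y_o$. To meet their positivity assumption, replace $h_P$ by $h_P+\epsilon$ and let $\epsilon\downarrow0$.

**(c)** We recall the recursion of [MK]. Nodes are non-backtracking walks $(o,I_1,v_1,I_2,\dots)$, stopped at the first repetition. Messages travel towards the root.

* A node that repeats a variable or factor, or is cut off by the truncation, sends the probability simplex.
* Any other variable node sends the product of its incoming boxes. If an incoming message is the simplex, it sends the simplex instead.
* Any other factor node $I$, with parent variable $v$, sends the smallest box containing the normalizations of all nonzero functions $\sum_{x_{I\setminus v}}\psi_I\,g$. Here $g$ ranges over all functions between the product of the incoming lower bounds and the product of the incoming upper bounds. A simplex has bounds $0$ and $1$.

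The root returns the smallest box containing the normalized products of its incoming messages, or the simplex if one of them is the simplex.

Say that a nonnegative vector *fits* a convex set $\mathcal B$ if it is zero or its normalization lies in $\mathcal B$. Sums of vectors that fit $\mathcal B$ also fit $\mathcal B$. We use the following form of a lemma from [MK].

**Lemma 6.** Let $\Psi(z_1,\dots,z_n)\ge0$ be nonzero. Suppose that for each $i$, with the other coordinates fixed arbitrarily, $z_i\mapsto\Psi(z)$ fits the box $[l_i,u_i]$. Then $p=\Psi/\sum\Psi$ satisfies
$$\prod_i l_i(z_i)\le p(z)\le\prod_i u_i(z_i).$$

*Proof.* By summation, $p(z_i=\cdot\mid z_{<i})$ lies in $[l_i,u_i]$ whenever it is defined. If $p(z)>0$, multiply these bounds. If $p(z)=0$, the first $i$ with $p(z_{\le i})=0$ has $l_i(z_i)=0$. ∎

Fix a feasible $h$. Let $\pi=(I_1,\dots,I_j)$ be the factors of a retained walk without repetitions, allowing $j=0$. The set $P=\{o\}\cup I_1\cup\dots\cup I_j$ is a cluster of size at most $k$.

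Let $\mathcal J_\pi$ consist of the factors that meet $P$ and are not in $\pi$. Give each $J\in\mathcal J_\pi$ its own copy $z_{u,J}$ of every $u\in J\cap P$, and define
$$\Phi_\pi(z)=\sum_{x_{\partial P}}h_P(x_{\partial P})\prod_{J\in\mathcal J_\pi}\psi_J\bigl((z_{u,J})_{u\in J\cap P},\,x_{J\setminus P}\bigr).$$

*Claim.* Let $\alpha=(\dots,v,I)$ be a retained factor node without repetitions, and let $\pi$ list the factors before $I$. With all other copies fixed, $z_{v,I}\mapsto\Phi_\pi(z)$ fits the message sent by $\alpha$.

We prove the claim by induction from the leaves. Put $U=I\setminus P$ and $\pi'=(\pi,I)$. The arguments of $\Phi_{\pi'}$ are of two kinds:

* the old copies $z_{u,J}$ with $u\in P$ and $J\ne I$;
* new copies $z_{u,J}$ with $u\in U$, $J\ni u$ and $J\ne I$.

Fix the old copies, and let $\Psi$ be the resulting function of the new ones. Write $\Psi[x_U]$ for its value when each new copy $z_{u,J}$ equals $x_u$. Constraint (1) with $Q=P\cup U$ gives
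$$\Phi_\pi(z)=\sum_{x_U}\psi_I\bigl((z_{u,I})_{u\in I\cap P},\,x_U\bigr)\,\Psi[x_U].\tag{4}$$
If $\Psi=0$, there is nothing to prove.

Otherwise, each new copy $z_{u,J}$ corresponds to the node $(\alpha,u,J)$. This node has no repetition because $u\notin P$. By induction, Lemma 6 applies to $\Psi$ with the messages of these nodes, using $[0,1]$ for nodes that are cut off.

Every $u\in(I\cap P)\setminus\{v\}$ sends the simplex to $\alpha$. Indeed, $u$ either already occurs on the walk or belongs to an earlier factor, which is then a repeated child of $(\alpha,u)$. Therefore
$$g=\frac{\Psi[x_U]}{\sum\Psi}\prod_{u\in(I\cap P)\setminus\{v\}}\mathbf 1\{x_u=z_{u,I}\}$$
is one of the functions allowed in the update at $\alpha$. Equation (4) now proves the claim.

Finally, $y_o(a)=\Phi_\emptyset(a,\dots,a)$. By the claim and Lemma 6, a positive multiple of $y_o$ lies between the products of the bounds entering the root. Hence $y_o$ lies in the output. ∎

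## 3. Proof of Theorem 3

We use three elementary facts.

First, $W$ is a jointly convex metric.

Second, given a pinning, the connected components of unpinned vertices are independent. The law of each component depends only on the adjacent pinned values.

Third, if two pinnings $\xi,\zeta$ have the same domain and differ in $j$ places, then
$$d_1(\mu^\xi,\mu^\zeta)\le2j\chi,\qquad W(\mu^\xi,\mu^\zeta)\le2jK.\tag{5}$$
To see this, unpin the $j$ variables one at a time and then pin them to their new values. Every intermediate assignment is a restriction of $\xi$ or $\zeta$, so it is a pinning.

The plan is to prove that coupling costs only $O(\log\log N)$ inside a region of $N$ vertices. We then show that $K$ is at most twice the cost in a region with $\log N=O(K)$. Together these give $K=O(\log K)$, which bounds $K$.

The ingredients are random-order coupling (as in [CLMM]), shattering under random pinning (as in [CLV1]) and the choice of a sphere by averaging (as in [CFGZZ]).

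### Step 1: one round of random revealing

For distinct pinnings $\xi,\zeta$ with the same domain, let $D$ be their disagreement set. Let $U$ be the union of the unpinned components adjacent to $D$, and put $n=|D|+|U|$. All other components can be coupled identically, so
$$W(\mu^\xi,\mu^\zeta)\le n.\tag{6}$$
Set $A=(e^2\Delta)^{3\chi}$.

**Lemma 7.** There is a random pair of extensions $\xi',\zeta'$ with a common domain such that $W(\mu^\xi,\mu^\zeta)\le\mathbb E\,W(\mu^{\xi'},\mu^{\zeta'})$, and whose parameters $D',n'$ satisfy
$$\mathbb E|D'|^2\le A^2|D|^2,\qquad \mathbb E\,n'\le A\Delta|D|(2+\log n).$$

*Proof.* Give each $u\in U$ an independent exponential clock of rate $1$. When it rings, pin $u$ in both copies, using an optimal coupling of the two current marginals at $u$. Stop at time $t_0=\log(e^2\Delta)$.

Given the clocks, each copy is sampled sequentially from its own conditional law. Hence $\mathbb E\mu^{\xi'}=\mu^\xi$ and $\mathbb E\mu^{\zeta'}=\mu^\zeta$. Convexity of $W$ gives the first assertion.

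Let $j_t\ge1$ be the number of disagreements at time $t$. By (5), it increases by one at rate at most $2\chi j_t$. Thus
$$\frac{d}{dt}\mathbb E j_t^2\le2\chi\,\mathbb E\bigl[j_t(2j_t+1)\bigr]\le6\chi\,\mathbb E j_t^2,$$
and so $\mathbb E|D'|^2\le e^{6\chi t_0}|D|^2=A^2|D|^2$.

Each vertex of $U$ remains unpinned independently with probability $(e^2\Delta)^{-1}$. Let $L$ be the size of the largest remaining component in $U$, or $0$ if there is none. A union bound over connected sets gives
$$\Pr(L\ge j)\le n(e\Delta)^j(e^2\Delta)^{-j}=ne^{-j}\qquad(j\ge1).$$
So $L$ is stochastically dominated by $\log n$ plus a rate-one exponential variable. Hence $\|L\|_2\le\log n+\sqrt2$, and since $\Delta\ge2$,
$$\|1+\Delta L\|_2\le\Delta(2+\log n).$$

We have $D'\subseteq D\cup U$, so every remaining component adjacent to $D'$ lies in $U$. Therefore $n'\le|D'|(1+\Delta L)$. The Cauchy–Schwarz inequality completes the proof. ∎

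### Step 2: two rounds

Suppose $|D|=1$ and $n\le N$. Apply Lemma 7 twice, obtaining parameters $D_1,n_1$ and then $D_2,n_2$. The function $(2+\log x)^2$ is concave on $[1,\infty)$. By (6), Cauchy–Schwarz and Jensen's inequality,
$$
\begin{aligned}
W(\mu^\xi,\mu^\zeta)\le\mathbb E n_2
&\le A\Delta\,\mathbb E\bigl[|D_1|(2+\log n_1)\bigr]\\
&\le A^2\Delta\,(2+\log\mathbb E n_1)\\
&\le A^2\Delta\bigl(2+\log(A\Delta(2+\log N))\bigr)=:F(N).
\end{aligned}\tag{7}
$$

### Step 3: localization

We may assume $K\ge1$. Let $(\sigma,v,a)$ attain $K$, and let $(X,Y)$ be an optimal coupling of $\mu^\sigma$ and $\mu^{\sigma,v=a}$. Put $R=\lceil4K\rceil$.

By averaging, some sphere $S=S_r(v)$ with $1\le r\le R$ carries at most $1/4$ expected disagreements. Convexity and the triangle inequality give
$$K\le\mathbb E\,W(\mu^{\sigma,X_S},\mu^{\sigma,Y_S})+\mathbb E\,W(\mu^{\sigma,Y_S},\mu^{\sigma,Y_S,v=a}).$$

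By (5), the first term is at most $K/2$.

For the second term, write $\mu^{\sigma,Y_S}$ as a mixture over the value of $x_v$. Each resulting pair of pinnings differs at most at $v$. Since $S$ is pinned, the pair has $D\cup U\subseteq B_{r-1}(v)$. By (7), the second term is at most $F(\Delta^R)$.

Hence $K\le2F(\Delta^R)$. Since $2+R\log\Delta\le3K\Delta$, this gives
$$K\le C\bigl(2+\log(3A\Delta^2)+\log K\bigr),\qquad C=2A^2\Delta.$$
Substituting $\log K\le K/(2C)+\log(2C)-1$ yields
$$K\le4A^2\Delta\bigl(1+\log12+3\log(A\Delta)\bigr)\le12A^3\Delta^2.$$
The last step uses $1+\log12+3\log x\le3x$ for $x\ge2$. ∎

## 4. Proof of Theorem 2

### 4.1 Decay of influence

Let $\bar K=12\Delta^2(e^2\Delta)^{9\chi_0}$ and $\ell=\lceil4\bar K\rceil$. Theorem 3 gives $K\le\bar K$. The next lemma adapts an argument of [CFGZZ] so that only feasible pinnings are used.

For a pinning $\tau$ and distinct unpinned vertices $v,w$, let
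$$\iota^\tau(w,v)=\max_{c,c'}\mathrm{TV}(\mu_v^{\tau,w=c},\mu_v^{\tau,w=c'}),$$
where $c,c'$ range over the support of $\mu_w^\tau$.

**Lemma 8.** For $R\ge1$, the sum of $\iota^\tau(w,v)$ over unpinned $w\in S_R(v)$ is at most
$$\Gamma_R:=b^{-1}\bar K\,2^{-\lfloor R/\ell\rfloor}.$$

*Proof.* Define $K_r$ like $K$, but count only disagreements at distance at least $r$ from the newly pinned vertex. Then $K_r$ is nonincreasing and $K_0\le\bar K$. We show that $K_{r+\ell}\le K_r/2$.

Fix $(\sigma,v,a)$. As in Step 3, there is a coupling $(X,Y)$ and a sphere $S=S_j(v)$, with $1\le j\le\ell$, carrying at most $1/4$ expected disagreements.

Let $E$ be the set of vertices at distance at least $r+\ell$ from $v$. The laws $\mu^{\sigma,Y_S,v=a}$ and $\mu^{\sigma,Y_S}$ agree on $E$. Now pass from $(\sigma,X_S)$ to $(\sigma,Y_S)$ as in (5). Each step pins or unpins a vertex at distance at least $r$ from $E$, so it costs at most $K_r$ on $E$. The total expected cost is at most $2\cdot\frac14\cdot K_r$.

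It follows that $K_R\le\bar K2^{-\lfloor R/\ell\rfloor}$.

By the triangle inequality and (R2),
$$\iota^\tau(w,v)\le\frac1b\sum_c\mu_w^\tau(c)\,\mathrm{TV}(\mu_v^{\tau,w=c},\mu_v^\tau)
=\frac1b\sum_a\mu_v^\tau(a)\,\mathrm{TV}(\mu_w^{\tau,v=a},\mu_w^\tau).$$
The equality holds because both sums equal the total variation distance between the joint law of $(x_v,x_w)$ and the product of its marginals. Summing over $w$ gives at most $K_R/b$. ∎

### 4.2 The upper bound

The hypotheses pass to conditioned models, so it suffices to treat one model and one root. Choose $R=R(\Delta,b,\chi_0)$ with
$$\Gamma_R(1+R\log\Delta)\le\tfrac12,$$
and put $m=\Delta^{R+1}$.

Fix a feasible solution of $\mathrm{LP}_k$. Suppose $\sigma$ assigns a subset of a cluster $P$ and $y_P(\sigma)>0$. Every factor contained in the domain of $\sigma$ occurs in $y_P$, so $\sigma$ is a pinning by (R1). For $v\in P$, write $y_v^\sigma$ for the conditional marginal under $y_P$. It does not change when $P$ is enlarged.

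For $j\le k$, let
$$e_j=\max\mathrm{TV}(y_v^\sigma,\mu_v^\sigma),$$
taken over all such $P,\sigma,v$ with $|P|\le j$. We claim that
$$e_j\le\tfrac12e_{j+m}\qquad(j+m\le k).\tag{8}$$

Fix $P,\sigma,v$ with $v$ unassigned. Work in the cluster $Q=P\cup B_R(v)$, which has at most $j+m$ vertices. Let $\tau$ extend $\sigma$ by assigning some vertices of $S_R(v)$, with $y_Q(\tau)>0$. If $i$ vertices of the sphere remain unassigned, we show by induction on $i$ that
$$\mathrm{TV}(y_v^\tau,\mu_v^\tau)\le e_{j+m}\,\Gamma_R\sum_{p=1}^{i}\frac1p.\tag{9}$$
A similar harmonic sum appears in the sphere couplings of [CLMM, CFGZZ].

Suppose $i=0$. Under both $y_Q^\tau$ and $\mu^\tau$, the law of the unassigned variables in $B_{R-1}(v)$ is proportional to the product of the factors that meet them. So the two marginals are equal.

Suppose $i>0$. By Lemma 8, some unassigned $w\in S_R(v)$ has $\iota^\tau(w,v)\le\Gamma_R/i$. Write
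$$y_v^\tau-\mu_v^\tau=\sum_c y_w^\tau(c)\bigl(y_v^{\tau,w=c}-\mu_v^{\tau,w=c}\bigr)+\sum_c\bigl(y_w^\tau(c)-\mu_w^\tau(c)\bigr)\mu_v^{\tau,w=c},$$
omitting terms with coefficient zero. All remaining conditional laws exist by (R1).

The induction hypothesis bounds the first sum. The second has total variation norm at most
$$\mathrm{TV}(y_w^\tau,\mu_w^\tau)\,\iota^\tau(w,v)\le e_{j+m}\Gamma_R/i.$$
This proves (9).

Since $i\le\Delta^R$, the choice of $R$ gives (8). Iterating (8) yields
$$\mathrm{TV}(y_o,\mu_o)\le e_1\le2^{-\lfloor(k-1)/m\rfloor}$$
for every feasible solution. This proves (a). ∎

### 4.3 The lower bound

We may assume $\chi>\Delta^k$. After passing to a conditioned model, we have $\chi=d_1(\mu,\mu^{o=a})$ for some $o$ and $a$.

For each $u$, choose a set of values $E_u$ with
$$\mu_u^{o=a}(E_u)-\mu_u(E_u)=\mathrm{TV}(\mu_u^{o=a},\mu_u).$$
Put
$$H=\sum_{u\notin B_{k-1}(o)}\mathbf 1\{x_u\in E_u\}.$$
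Then $\mathbb E[H\mid x_o=a]-\mathbb EH\ge\chi-\Delta^k$.

Every cluster of size at most $k$ lies in $B_{k-1}(o)$, so $H$ does not depend on its variables. We can therefore define
$$h_P^\pm=Z^{-1}\sum_{x_{V\setminus\bar P}}\Bigl(1\pm\frac{H-\mathbb EH}{\Delta k\chi}\Bigr)\prod_{I\cap P=\emptyset}\psi_I.$$
These functions satisfy (1), just as (3) does. They satisfy (2) because $H-\mathbb EH$ has mean zero.

Individual summands can be negative, so we must check that $h_P^\pm\ge0$. Let $\xi$ assign $\partial P$. If $h_P^*(\xi)=0$, all summands vanish. Otherwise $\xi$ is a pinning by (R1), and
$$h_P^\pm(\xi)=h_P^*(\xi)\Bigl(1\pm\frac{\mathbb E[H\mid\xi]-\mathbb EH}{\Delta k\chi}\Bigr).$$
Pinning the vertices of $\partial P$ one at a time shows that
$$\bigl|\mathbb E[H\mid\xi]-\mathbb EH\bigr|\le|\partial P|\,\chi\le\Delta k\chi.$$
So both solutions are feasible. Their root marginals satisfy
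$$y_o^+(a)-y_o^-(a)=2\mu_o(a)\,\frac{\mathbb E[H\mid x_o=a]-\mathbb EH}{\Delta k\chi}\ge\frac{2b}{\Delta k}\Bigl(1-\frac{\Delta^k}{\chi}\Bigr).$$
This proves (b). ∎

## 5. Proof of Theorem 4

**The bound.** Assume $\chi>0$, and let $(\sigma,v,a)$ attain it. Choose $H=\sum_{u\in V}\mathbf 1\{x_u\in E_u\}$ with $\mathbb E^{\sigma,v=a}H-\mathbb E^\sigma H=\chi$. Define
$$M^2=\max_{\tau,w}\operatorname{Var}^\tau\bigl(\mathbb E^\tau[H\mid x_w]\bigr).$$
By (R2), $M\ge\sqrt b\,\chi$.

Take a maximizing pair $(\tau,w)$ and work under $\mu^\tau$. Put $S=S_r(w)$ and $f=(\mathbb E[H\mid x_w]-\mathbb EH)/M$. Then $f$ has variance $1$, and
$$M=\operatorname{Cov}(f,H)=\mathbb E\operatorname{Cov}(f,H\mid x_S)+\operatorname{Cov}\bigl(\mathbb E[f\mid x_S],\mathbb E[H\mid x_S]\bigr).$$

Given $x_S$, only the terms of $H$ in $B_{r-1}(w)$ are correlated with $f$. Their sum lies in $[0,\Delta^r]$, so the first term is at most $\Delta^r/2$.

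For the second term, reveal $S$ one vertex at a time. By the definition of $M$, each martingale increment of the conditional expectation of $H$ has conditional variance at most $M^2$. Hence $\operatorname{Var}(\mathbb E[H\mid x_S])\le|S|M^2$. By Cauchy–Schwarz, the second term is at most $\theta_rM$.

Thus $M\le\Delta^r/2+\theta_rM$, which gives the stated bound.

**Sharpness.** Let $d=\Delta-1\ge2$. Consider the zero-field Ising model with $\tanh\beta=1/d$ on finite balls of the $\Delta$-regular tree. These models are $b$-regular for a fixed $b$. Pinning the centre changes a marginal at distance $j$ by $d^{-j}/2$, so $\chi$ is unbounded.

Now fix any pinning and an unpinned root $v$. The joint law $(p_{ij})$ of two adjacent unpinned spins has odds ratio $e^{4\beta}$. By Cauchy–Schwarz, the product of its row sums and the product of its column sums are each at least $(\sqrt{p_{00}p_{11}}+\sqrt{p_{01}p_{10}})^2$. So the correlation of the two spins is at most
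$$\frac{p_{00}p_{11}-p_{01}p_{10}}{(\sqrt{p_{00}p_{11}}+\sqrt{p_{01}p_{10}})^2}=\tanh\beta=\frac1d.$$

The odds ratio is unchanged if we keep the channel from child to parent and vary its input law. By [AG], the relative-entropy contraction coefficient of a channel equals the supremum of its squared maximal correlation over input laws. This channel therefore contracts mutual information by a factor of at most $d^{-2}$.

Let $J_u$ be the mutual information between $x_u$ and the spins of $S=S_r(v)$ in the subtree at $u$. The child subtrees are independent given $x_u$. So for $u$ above $S$,
$$J_u\le d^{-2}\sum_cJ_c,$$
where $c$ runs over the unpinned children. It follows that $J_v\le|S|d^{-2r}\log2$.

For a binary spin, Pinsker's inequality and (R2) give $\rho^\sigma(v,r)^2\le J_v/b$. Since $|S|\le\frac32d^r$, we obtain
$$\rho^\sigma(v,r)\,|S|^\gamma=O\bigl(d^{-(1/2-\gamma)r}\bigr)\qquad(0\le\gamma\le\tfrac12),$$
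uniformly over the family. For $\gamma<1/2$ this tends to zero, although $\chi$ is unbounded. ∎

## 6. Proof of Corollary 5

**The algorithm.** Let $N=|V|$. Process the variables in order, conditioning on the values already chosen. At each variable, increase $k$ until the width is at most $\varepsilon/(8qN)$. This always happens, by Theorem 1(a).

Choose the value with the largest lower bound. That bound is at least $1/(2q)$, so its interval has endpoint ratio at most $1+\varepsilon/(4N)$.

For the resulting assignment $x$, the number $Z$ equals $\prod_I\psi_I(x_I)$ divided by the product of the $N$ conditional probabilities. Multiplying the intervals encloses $Z$ within a ratio of $e^{\varepsilon/4}\le1+\varepsilon$.

**Condition 1.** By Theorem 2(a), a level $k=O(\log(2N/\varepsilon))$ suffices. The running time is then polynomial by Theorem 1(a). The algorithm needs no knowledge of $\chi$ or $b$. Theorem 3 bounds $K$.

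It remains to show that conditions 2 and 3 each imply condition 1.

**Condition 2.** By (R2), a centred function $f(x_v)$ of variance at most $1$ satisfies $|f|\le b^{-1/2}$ on the support. Hence $\mathbb E[f\mid x_{S_r(v)}]$ ranges over an interval of length at most $2C\lambda^r/\sqrt b$. This gives
$$\theta_r\le C\lambda^r\sqrt{\Delta(\Delta-1)^{r-1}/b}\longrightarrow0,$$
so Theorem 4 applies.

**Condition 3.** We use the standard stability argument; compare [CLV2]. Let $(\sigma,v,a)$ attain $\chi$, and take $H$ as in Section 5 with the term for $v$ removed. The function
$$p(t)=\frac{\mathbb E^\sigma[\mathbf 1\{x_v=a\}e^{tH}]}{\mathbb E^\sigma e^{tH}}$$
is analytic for $|t|<\eta$.

Adding a field $z$ on the value $a$ at $v$ shows that $1+(e^z-1)p(t)\ne0$ for $|z|\le\eta$. The values $e^z-1$ cover the disc of radius $1-e^{-\eta}$ about $0$, so $|p(t)|\le(1-e^{-\eta})^{-1}$. Cauchy's estimate gives
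$$b(\chi-1)\le|p'(0)|\le\frac1{\eta(1-e^{-\eta})}.$$
So $\chi$ is bounded. ∎

## 7. Scope

The polytopes $\mathcal P_k$ need not contain the BP marginal, and this is what allows them to shrink to a point. They determine each coordinate of the BP error to within $\omega_k$. Under the conditions of Theorem 1(b) or (c), the convex hull of $\mathcal P_k$ and the BP marginal still lies in the box of [MK], so their joint bound is refined as well.

The constant $m$ in our proof is doubly exponential in $\chi_0$, so the running-time guarantees are asymptotic. The lower bound in Theorem 2(b) concerns this hierarchy and the bounds it refines, not all algorithms. The sharpness in Theorem 4 concerns maximal correlation, and we do not claim that the rate in Corollary 5(2) is optimal.
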